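\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\ZZ}{{\mathbb Z}} \newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathcal C}} \newcommand{\ee}{{\rm e}}
\newcommand{\Tr}{\operatorname{Tr}} \newcommand{\tr}{\operatorname{tr}}
\newcommand{\rat}{_{\rm rat}}
\newcommand{\QED}{\hspace*{\fill}Q.E.D.\vskip2mm}
\newcommand{\stat}[1]{\vskip2mm{\bf #1:}}
\newcommand{\Proof}{\vskip2mm{\it Proof:} }
\begin{document}

\title{\bf The gauge group behind the continuum sectors \\
of a chiral conformal field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Virasoro algebra with $c=1$ owes its continuum of superselection
sectors to a gauge group: it is the fixpoint algebra of a rational theory.
We prove a general structure theorem of this kind, for any value of the
central charge. If the vacuum partition function of a conformal net obeys
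Cardy's formula up to a power of the temperature, then the net is the
fixpoint net, under a compact Lie group, of the tensor product of a
completely rational net with finitely many $U(1)$ current algebras. The
gauge group is extracted from the fusion of the continuum sectors close to
the vacuum. The main tool is a detailed balance relation for the DHR
product which holds in every conformal net, also for infinite statistics.
\\[2mm] PACS 11.10.Cd, 11.25.Hf
\end{abstract}

\section{Introduction}
A chiral conformal field theory is ``completely rational'' if it has
finitely many superselection sectors, all with finite statistics. The
sectors of such a theory form a modular tensor category \cite{KLM}. Every
other theory has uncountably many sectors or sectors with infinite
statistics \cite{LX}, and little is known in general about their origin.

Computations of fusion rules for such sectors rely on a presentation of the
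model in terms of a simpler one. Rehren and Tuneke \cite{RT} treat the
Virasoro algebra with $c=1$ as the fixpoint algebra of the $SU(2)$ current
algebra at level one, and obtain its continuum sectors from local gauge
transformations. The $U(1)$ current algebra has a continuum of charges, and
its twisted sectors were recently analysed in \cite{MS}. These examples show
two sources of a continuum: gauge symmetry and free currents.

One would like to know whether there are others, and whether a gauge group
can be detected when it is not given in advance. The theorem of Doplicher
and Roberts \cite{DR} reconstructs a group from sectors with finite
permutation statistics, but nothing guarantees that a chiral theory has
such sectors. The available answers are classification results for $c<1$
\cite{KL} and for $c=1$ \cite{C,X,CGG,GR}.

In the present paper we answer both questions for arbitrary central charge.
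The only assumption concerns the vacuum partition function
$Z(\beta)=\Tr\ee^{-\beta L_0}$. We require that for some $N$ and some
sequence $\beta\to0$
\begin{equation}\label{cardy}
Z(\beta)\;\geq\;\beta^N\,\ee^{\pi^2c/6\beta}.
\end{equation}
In other words, Cardy's formula \cite{Ca} for $\log Z$ holds up to
logarithmic corrections. We show that the net then has the form
$$A=\big(U(1)^n\otimes A\rat\big)^G,$$
where $U(1)^n$ is the net of $n$ abelian currents, $A\rat$ is completely
rational, and $G$ is a compact Lie group (Theorem 2.9). Nothing is assumed
about the sectors of $A$, about generating fields, or about strong
additivity. Some lower bound on $Z$ is needed, since it is what excludes the
Virasoro algebras with $c>1$.

The statement resembles Gromov's theorem on groups of polynomial growth
\cite{Gr}. We borrow from the work of Shalom and Ozawa on that theorem
\cite{Sh,O} the idea that slow growth forces a cocycle to have a
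finite-dimensional part. Our cocycle is the derivative of a family of
continuum sectors at the vacuum. If it had no part with finite statistics,
then small conformal weights would simply add under fusion. This
contradicts a detailed balance relation (Prop.\ 2.3), by which fusion must
lower the weight about as often as it raises it. The necessary estimates
rest on the operator identities of Buchholz, D'Antoni and Longo \cite{BDL}
and on recent theorems of Henriques and Tener \cite{HT1,HT2,HT3}.

\section{Continuum sectors and gauge symmetry}
Let $A$ be a conformal net: a local, diffeomorphism covariant net of von
Neumann algebras $A(I)$ over the arcs of the circle, with positive energy
and a unique cyclic vacuum vector $\Omega\in H$ \cite{CKLW}. The vacuum
state is $\omega_0$, and $I'$ is the complement of $I$. We freely use the
Reeh--Schlieder and Bisognano--Wichmann theorems, Haag duality, the type III
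property, the split property \cite{MTW}, and the finiteness of $Z(\beta)$
\cite{HT3}. The trivial net counts as completely rational.

Representations are locally normal and, except for the ultraproducts below,
separable. Every representation $\rho$ is covariant with positive energy
under a central extension of the diffeomorphism group, and
$U_\rho(g)=\rho(U(g))$ if $g$ is supported in an arc \cite{DFK,W,Gui}. In
particular, the M\"obius generators $L_0,L_{\pm1}$ commute with
intertwiners, and $\ee^{2\pi iL_0}$ is a scalar if $\rho$ is irreducible. A
vector with $L_0=0$ generates a copy of the vacuum representation.

A {\it field} of charge $\rho$ localized in $I$ is a bounded operator
$\Psi:H\to H_\rho$ which intertwines $A(I')$. Such fields form a space
$F_\rho(I)$, and $F_\rho(I)\Omega$ is dense. Diffeomorphisms act by
$g\Psi=U_\rho(g)\Psi U(g)^*$, and those supported in $I'$ act trivially. For
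every representation $\pi$, a field also defines an operator from $H_\pi$ to
the DHR product $H_{\rho\times\pi}$ \cite{DHR,Gui}. This operator transforms
covariantly, commutes with the self-intertwiners of $\pi$, and satisfies
$$(\Psi'\xi',\Psi\xi)=(\xi',\pi(\Psi'^*\Psi)\xi).$$
In such formulae all arcs are taken inside $S^1\setminus\{1\}$.

Let $I_\pm$ be the upper and lower half circles, $M=A(I_+)$, and $\Delta,J$
the modular data of $(M,\Omega)$. Let $\Delta_\rho^{it}$ implement in $\rho$
the same M\"obius flow as $\Delta^{it}$. The conjugate representation is
$\bar\rho(a)=J_\rho\rho(JaJ)J_\rho^{-1}$ with an antiunitary $J_\rho$, and
we put $S_\rho=J_\rho\Delta_\rho^{1/2}$. Let $r_\theta$ be the rotations,
and $g_s$ the M\"obius flow from $-i$ to $i$ with unit speed at the point
$1$. Then \cite{BDL}
\begin{equation}\label{bdl}
\Delta_\rho^{1/4}U_\rho(g_s)\Delta_\rho^{-1/4}\subset\ee^{-sL_0}\quad(s\geq0),
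\qquad S_\rho U_\rho(g)\supset U_{\bar\rho}(g)S_\rho .
\end{equation}
The first product is densely defined. The second formula is Borchers'
commutation relation, valid for $g$ in the connected semigroup of M\"obius
transformations which map $I_+$ into itself.

We also use the $L^p$ spaces of a von Neumann algebra $P$ \cite{Te}. Let
$D\in L^1(P)$ be the density of a faithful normal state, and
$\eta\in L^2(P)$. Then
\begin{equation}\label{L4}
|(\eta,x\eta)|\leq C^2\|D^{1/4}xD^{1/4}\|_2\;\;\forall x\in P
\quad\Longleftrightarrow\quad
\eta=D^{1/4}\tilde\eta,\;\;\|\tilde\eta\|_4\leq C.
\end{equation}
Indeed, the left side means that $\eta\eta^*=D^{1/4}kD^{1/4}$ with $k\geq0$
and $\|k\|_2\leq C^2$, and $\tilde\eta$ is obtained by polar decomposition.

\vskip2mm
The torus with partition function $Z(\beta)$ can be cut along either of its
two cycles. We first construct the representation which lives on the cycle
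of length $\beta$. Let $\CC_s=M\cap g_s(M)'$ for $s>0$. For $b\in\CC_s$ and
$x\in M$,
$$\|\Delta^{1/2}bU(g_s)x\Omega\|=\|b^*g_s(x^*)\Omega\|
\leq\|b\|\,\|\Delta^{1/2}x\Omega\|.$$
By interpolation, $\Delta^{1/4}bU(g_s)\Delta^{-1/4}$ has a bounded closure
$T_s(b)$, and
\begin{equation}\label{T}
(\Delta^{-1/4}x'^*\Omega,T_s(b)\Delta^{1/4}x\Omega)
=(\Omega,x'g_s(x)\,b\,\Omega)\qquad(x\in M,\;x'\in M').
\end{equation}
One has $T_s(1)=\ee^{-sL_0}$, $T_s(b)T_{s'}(b')=T_{s+s'}(b\,g_s(b'))$, and
$T_s(b)^*=T_s(b^\circ)$ with $b^\circ=g_s(JbJ)$. Finally, let
$\gamma(\ee^{i\theta})=g_{\beta\theta/2\pi}(1)$ for $0<\theta<2\pi$. On each
arc $I\Subset S^1\setminus\{1\}$ this map agrees with a diffeomorphism, so it
acts on the observables and fields localized there.

\stat{2.1.~Lemma} There are a representation $\pi_\beta$ of $A$, a unit
vector $\Theta$, and a continuous unitary group $W(\theta)$ which fixes
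$\Theta$ and implements the rotations, such that
$$(\Theta,\pi_\beta(a)\Theta)=Z(\beta)^{-1}\Tr T_\beta(\gamma a)
\qquad(a\in A(I),\;I\Subset S^1\setminus\{1\}).$$

\Proof For an arc $K=(y,y+s)$ of $\RR/\beta\ZZ$ with $s<\beta$, let
$\CC(K)=g_y(\CC_s)$, different lifts being identified by $g_\beta$. Given a
partition of this circle into two or more arcs of lengths $s_j$, define a
functional $\chi$ on the algebraic tensor product of their algebras by
$$Z(\beta)^{-1}\Tr\,T_{s_1}(b_1)\cdots T_{s_k}(b_k).$$
We shall see that the factors are Hilbert--Schmidt operators. The product
rule for $T_s$ and the cyclicity of the trace then show that $\chi$ is
rotation invariant and unchanged when adjacent arcs are merged.

Let $P=M\bar\otimes M'$, and let $D$ be the density of
$\omega_0\otimes\omega_0$. The formula
$$\tr\big([T]\,D^{1/4}(x\otimes x')D^{1/4}\big)
=(\Delta^{-1/4}x'^*\Omega,T\Delta^{1/4}x\Omega)$$
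defines a unitary map $T\mapsto[T]$ from the Hilbert--Schmidt operators onto
$L^2(P)$. By the split property, $x\otimes x'\mapsto g_s(x)x'$ is a normal
representation of $P$ on $H$, and $\Omega$ is cyclic and separating for it.
We identify it with $L^2(P)$, so that the commutant $\CC_s$ acts by right
multiplications, $b\eta=\eta\tilde b$. By (\ref{T}) with $b=1$ and
(\ref{L4}), $\Omega=D^{1/4}\xi_s$ with $\xi_s\in L^4(P)$. Then (\ref{T})
shows that $T_s(b)$ is Hilbert--Schmidt, with
$$[T_s(b)]=\xi_s\tilde b\,\xi_s^*.$$
The right support of $\xi_s$ is $1$ because $\Omega$ is cyclic. Its left
support is $1$ because $\ee^{-sL_0}M$ is dense among the Hilbert--Schmidt
operators, by the Reeh--Schlieder theorem for Gibbs states.

For a partition into two arcs of lengths $s$ and $s'$, put
$\Theta=Z(\beta)^{-1/2}\xi_{s'}^*\xi_s\in L^2(P)$. Then
$$\chi(b\otimes b')=\big(\Theta,(\widetilde{b'^\circ})^*\,\Theta\,\tilde b\big).$$
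Thus the two algebras act on $L^2(P)$ as all right and all left
multiplications. Hence $\chi$ is positive, and normal on each of them. Since
both supports of $\Theta$ are $1$, it is cyclic for each algebra separately.

Let $H_K$ be the GNS space of $\chi$ on $\CC(K)$, and $K\subset\tilde K$.
The vectors $b'\Theta$ with $b'\in\CC(\tilde K')\subset\CC(K')$ are dense in
$H_{\tilde K}$. Each can be approximated by $\CC(K)\Theta$, because this is
true for the partition $(K,K')$ and the distances are computed from $\chi$.
So the isometry $H_K\to H_{\tilde K}$ is onto. For two arcs with disjoint
closures, the two ways of joining them give the same identification, since
both give the scalar products $\chi(b^*\otimes b')$. All algebras $\CC(K)$
therefore act compatibly on one Hilbert space. Their restrictions to the
observables localized along $g_y(1)$, $y\in K$, define $\pi_\beta$, and
$W(\theta)$ comes from the invariance of $\chi$. \QED

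The vector $\Theta$ encodes the modular transform of the vacuum character.
From now on let $\ell=4\pi^2/\beta$ and
$$\zeta(\ell)=\ee^{-\pi^2c/6\beta}\,\ee^{\beta c/24}\,Z(\beta).$$
We call the spectral measure of an operator in a vector its distribution.

\stat{2.2.~Lemma} There is a positive measure $\nu$ on $[0,\infty)$ with
$\zeta(\ell)=\int\ee^{-\ell h}d\nu(h)$ for all $\ell>0$. The distribution of
$L_0$ in $\Theta$ is $d\nu_\ell(h)=\zeta(\ell)^{-1}\ee^{-\ell h}d\nu(h)$.

\Proof We compute the moments of $L_0$. Let $t(y)$ be the stress-energy
tensor at $g_y(1)$ in the coordinate $y$, including the Schwarzian term. Let
$b=t(f_1)\cdots t(f_k)$ with real $f_j$ supported in $(0,s)$, $s<\beta$. We
first extend (\ref{T}) to this operator.

Let $L(z)=\sum L_nz^{-n-2}$. By the energy bounds, the product
$L(z_1)\cdots L(z_k)\ee^{-sL_0}$ is Hilbert--Schmidt for
$1>|z_1|>\dots>|z_k|>\ee^{-s}$. By locality it extends to all
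$\ee^{-s}<|z_j|<1$, with poles only at coinciding points. Let ${\cal D}$ be
spanned by the vectors $\ee^{uL_{-1}}v$, with $v$ of finite energy and $u$ in
the upper half disc. This space is dense and invariant under $\Delta^{it}$,
hence a core for $\Delta^{1/4}$. On it, $\Delta^{1/4}$ implements the
complex M\"obius transformation $g_y(1)\mapsto\ee^{-y}$. The correlation
functions between such vectors are rational and M\"obius covariant, so
$$(\Delta^{1/4}v_1,bU(g_s)v_2)=(v_1,T_s(b)\Delta^{1/4}v_2)
\qquad(v_1,v_2\in{\cal D}).$$
Here $T_s(b)$ is the above product, written in the coordinate $y=-\log z$
and smeared with the $f_j$, as a boundary value from monotonically ordered
arguments of the $z_j$. Passing to limits first in $v_1$ and then in $v_2$
gives (\ref{T}).

Applied to $b^*b$, this shows by (\ref{L4}) that $b\Omega=D^{1/4}\xi_b$ with
$\xi_b\in L^4(P)$. The map
$D^{1/4}\xi\mapsto Z(\beta)^{-1/2}\xi_{\beta-s}^*\xi$ commutes with $\CC_s$,
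and hence with the spectral projections of each $t(f)$. By induction on $k$,
$\Theta$ lies in the domain of $\pi_\beta(t(f_1))\cdots\pi_\beta(t(f_k))$,
and the expectation value of this product is
$Z(\beta)^{-1}\Tr\,T_s(b)\ee^{-(\beta-s)L_0}$. This is a correlation
function on the torus.

In $\pi_\beta$ one has $L_0-c/24=\frac\beta{2\pi}\int_0^\beta t(y)dy$. Insert
a partition of unity so fine that any $k$ of its supports lie in a common
arc. The $k$-th moment of $L_0-c/24$ becomes the integral of the torus
$k$-point function over $k$ parallel copies of the cycle of length $\beta$.
By the Ward identities \cite{Z}, that function is obtained from the
character $X=\ee^{\beta c/24}Z(\beta)$ by a modular covariant differential
operator which depends only on $c$. Integration over the cycles of length
$2\pi$ turns this operator into $(-\partial_\beta)^k$, as one sees on the
Verma characters. By covariance, integration over the other cycles turns it
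into $(-\partial_\ell)^k$. So the moments are $X^{-1}(-\partial_\ell)^kX$.

Since $X$ is analytic for ${\rm Re}\,\ell>0$ and $\zeta=\ee^{-\ell c/24}X$,
we obtain $(\Theta,\ee^{-uL_0}\Theta)=\zeta(\ell+u)/\zeta(\ell)$, first for
$|u|<\ell$ and then for all $u>-\ell$. The claim follows from $L_0\geq0$ and
the uniqueness of Laplace transforms. \QED

To study fusion with $\pi_\beta$ we need conjugate fields. With infinite
statistics these need not be bounded. We call $\Psi\in F_\rho(I_+)$
{\it regular} if $S_\rho\Psi\Omega=\bar\Psi\Omega$ for some
$\bar\Psi\in F_{\bar\rho}(I_+)$. For any M\"obius transformation $g$, we then
call $g\Psi$ regular in $gI_+$. Regularity is preserved by the operations
\begin{equation}\label{conj}
\overline{\rho(x)\Psi y}=\bar\rho(y^*)\bar\Psi x^*\quad(x,y\in M),
\qquad\overline{g\Psi}=g\bar\Psi\quad(gI_+\subset I_+).
\end{equation}
The first rule is a direct computation for analytic $x,y$, and extends
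because $S_\rho$ is closed. The second is (\ref{bdl}). It shows that a
regular field remains regular in every larger arc. The first rule, with
$x=y^*=U(g)$, shows that it remains regular under diffeomorphisms supported
in such an arc. Hence the image of a regular field under any diffeomorphism
is regular in every arc which contains the closure of the image arc.

Define $L'$ by $\ee^{i\theta L'}=\ee^{i\theta L_0}W(\theta)^{-1}$. This group
commutes with $\pi_\beta(A)$, so it also acts on $\rho\times\pi_\beta$.
Functions of $L'$ and of $L_0$ agree on $\Theta$. Fix an arc
$I_1\Subset I_+$. For $\Psi\in F_\rho(I_1)$, let $m_\Psi$ be the
distribution of the energy transfer $L_0-L'$ in the vector $\Psi\Theta$. The
distribution of $L'$ in this vector is at most $\|\Psi\|^2\nu_\ell$.
Therefore $\int\ee^{-uw}dm_\Psi(w)<\infty$ for $0\leq u<\ell$.

\stat{2.3.~Proposition} Let $\rho$ be irreducible, and let $\Psi$ be regular
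in $I_1$. Then
$$dm_{\bar\Psi}(-w)=\ee^{-\ell w}\,dm_\Psi(w).$$

\Proof Let $\kappa$ be the value of $\ee^{2\pi iL_0}$ in $\rho$. For $\theta$
near $\pi$, consider
$$f(\theta)=(\Theta,\pi_\beta(\Psi^*\,r_\theta\Psi)\Theta)
=\int\ee^{i\theta w}dm_\Psi(w).$$
We derive an exchange relation and a periodicity for $f$.

For $\eta,\eta'$ in the domain of $S_\rho$, the identity
$\ee^{-i\pi L_0}\Delta_\rho=\Delta_\rho^{-1}\ee^{-i\pi L_0}$ gives
$$(\eta,\ee^{i\pi L_0}\eta')=\kappa\,(\ee^{i\pi L_0}S_\rho\eta',S_\rho\eta).$$
Take $\eta=\Psi x\Omega$ with $x\in M$, and
$\eta'=(r_{\theta-\pi}\Psi)\Omega$. By (\ref{conj}), the local operators
$\Psi^*\,r_\theta\Psi$ and $\kappa\,(r_\theta\bar\Psi)^*\bar\Psi$ agree on
$\Omega$, so they are equal. Thus
\begin{equation}\label{exch}
f(\theta)=\kappa\int\ee^{-i\theta w}dm_{\bar\Psi}(w).
\end{equation}

The field $\Phi=\gamma\Psi$ is localized between $1$ and $g_s(1)$ for some
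$s<\beta/2$. It is regular in $I_+$ and in $g_sI_-$. For $x\in M$,
(\ref{conj}) gives
$\|\Delta_\rho^{1/2}\Phi U(g_s)x\Omega\|\leq
\|\bar\Phi\|\,\|\Delta^{1/2}x\Omega\|$, so that
$$T=\Delta_\rho^{1/4}\Phi U(g_s)\Delta^{-1/4}$$
is bounded by interpolation. The same argument for $g_{-s}\Phi$ in $I_-$,
followed by taking adjoints, shows that
$T'=\Delta^{1/4}\Phi^*U_\rho(g_s)\Delta_\rho^{-1/4}$ is bounded. With
$y=\beta\theta/2\pi$, Lemma 2.1 and (\ref{bdl}) yield
$$Z(\beta)f(\theta)=\Tr T_\beta(\Phi^*\,g_y\Phi)
=\Tr\,T'\,\ee^{-(y-s)L_0}\,T\,\ee^{-(\beta-y-s)L_0}.$$
The first exponential acts in $\rho$ and is a contraction. The second acts in
the vacuum representation and is of trace class. So $f$ is analytic in a
vertical strip around $\theta=\pi$. The shift $\theta\to\theta+i\ell$ is
$y\to y+2\pi i$, hence $f(\theta+i\ell)=\kappa^{-1}f(\theta)$.

The integral over $m_\Psi$ represents $f$ for $0<{\rm Im}\,\theta<\ell$, and
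(\ref{exch}) represents it for $-\ell<{\rm Im}\,\theta<0$. In the latter
range we conclude
$\int\ee^{i\theta w}\ee^{-\ell w}dm_\Psi=\int\ee^{-i\theta w}dm_{\bar\Psi}$,
which proves the claim. \QED

We shall apply this relation to sectors which approach the vacuum. This
requires estimates which are uniform in the sector. For a vector $\xi$ in a
representation $\rho$, let
$$\|\xi\|_I^2=\sup\big\{|(\xi,\rho(a)\xi)|:\;a\in A(I),\;
\|\Delta_I^{1/4}a\Omega\|\leq1\big\},$$
where $\Delta_I$ is the modular operator of $(A(I),\Omega)$. This quantity
increases with $I$. If $H_\rho$ is identified with $L^2(A(I))$, it is the
$L^4$ norm in (\ref{L4}). In particular, $F_\rho(I')\Omega$ is dense in this
norm among the vectors for which it is finite. For every arc $I$ shorter
than $\pi$ there are constants $s$ and $C$, independent of $\rho$, such that
\begin{equation}\label{HT}
\|\ee^{-sL_0}\xi\|_I\leq C\|\xi\|.
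\end{equation}

This follows from two theorems of Henriques and Tener. By
\cite[Thm.\ A]{HT3}, two disjoint discs inside a third one define a bounded
operator $H\otimes H\to H$, compatible with the insertion of local operators
along arcs. Take for one disc the round disc which meets the circle
orthogonally in $I$. The insertion of $a\in A(I)$ in it is the vector
$\Delta_I^{1/4}a\Omega$. Hence $\|O^*aO\|\leq C\|\Delta_I^{1/4}a\Omega\|$ if
$O$ is the operator of an annulus, with outer boundary $S^1$, which covers
the inner part of this disc. We choose the annulus to avoid the origin and to
have zero width outside some larger arc, so that $O$ is a local operator. By
\cite{HT1}, the semigroup of annuli acts by bounded operators in every
representation, extending the action of the localized annuli. So
$\ee^{-sL_0}=\rho(O)O'$ with bounded $O'$ if $s$ is large, and (\ref{HT})
follows. The constant is uniform because the same applies to countable direct
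sums of representations.

Given representations $\rho_n$, take limits along a free ultrafilter. In the
ultraproduct of their Hilbert spaces, consider the closed span of the bounded
sequences whose $L_0$ spectrum is uniformly bounded. It is invariant under
the M\"obius group, and under local operators which are smooth under
rotations. By (\ref{HT}) the algebra of a short arc preserves it and acts
normally, and by covariance so does every $A(I)$. We obtain a representation
$\hat\rho$. Its M\"obius action is the limit of the given ones, since
M\"obius transformations are products of localized diffeomorphisms. Only
separable subrepresentations of $\hat\rho$ will be used.

Fix arcs $I_1\Subset I\Subset I_2\Subset I_+$.

\stat{2.4.~Lemma} The formula $\Psi\Omega\times\xi=\Psi\xi$ extends to a
bilinear product with values in $H_{\rho\times\pi}$ and with
$\|\eta\times\xi\|\leq\|\eta\|_{I'}\|\xi\|_I$. If $\|\eta\|_{I_1'}$ and
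$\|\xi\|_{I_2}$ are finite, then
$U(g)(\eta\times\xi)=U(g)\eta\times U(g)\xi$ for M\"obius transformations
near the identity.

Let $\eta_n,\xi_n$ have limits $\hat\eta,\hat\xi$ in $\hat\rho,\hat\pi$, and
let $\|\eta_n\|_{I_1'}$ and $\|\xi_n\|_{I_2}$ be bounded. Then the norm of
$\eta_n\times\xi_n$, and the distribution of $L_0$ in this vector, converge
to those of $\hat\eta\times\hat\xi$.

\Proof Define vectors in $H$ by
$$(\xi',\pi(a)\xi)=(v(\xi',\xi),\Delta_I^{1/4}a\Omega),\qquad
(\eta',\rho(a')\eta)=(\Delta_I^{-1/4}a'^*\Omega,v'(\eta',\eta))$$
for $a\in A(I)$, $a'\in A(I')$. For fields localized in $I$ one has
$v'(\Psi'\Omega,\Psi\Omega)=\Delta_I^{1/4}\Psi'^*\Psi\Omega$. Hence
\begin{equation}\label{vv}
(\eta'\times\xi',\eta\times\xi)=(v(\xi',\xi),v'(\eta',\eta)).
\end{equation}
This gives the bound, and the extension follows by density. Covariance holds
for $\eta\in F_\rho(I_1)\Omega$ and extends in the same way.

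Along the given sequences, the vectors $v$ and $v'$ are bounded and converge
weakly to those of the limits. The vectors $v$ converge in norm, because they
lie in the image of a ball under the adjoint of
$\Delta_{I_2}^{1/4}\Delta_I^{-1/4}$, which is compact by (\ref{bdl}). So
(\ref{vv}) converges. With a slightly smaller $I_2$, the same holds after
rotating $\eta_n$ and $\xi_n$ by small angles $\theta_n$. Thus the
characteristic functions of $L_0$ converge uniformly near zero. The
distributions are therefore tight. They converge because a measure on
$[0,\infty)$ is determined by its characteristic function near zero. \QED

We call a sequence of unit vectors $\eta_n$ in representations $\rho_n$
{\it light} if $L_0\eta_n=\epsilon_n\eta_n$ with $0<\epsilon_n\to0$. Then
$L_1\eta_n=0$ and $\|L_{-1}\eta_n\|^2=2\epsilon_n$ for large $n$, and the
limit $\hat\eta$ is a vacuum vector. The states of the $\eta_n$ converge to
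$\omega_0$ in norm on short arcs, by the compactness just used. By asymptotic
M\"obius invariance they do so on all arcs.

\stat{2.5.~Lemma} Every representation has a nonzero field which is regular
in $I_1$. For a light sequence there are such fields $\Psi_n$ with
$\|\Psi_n\|,\|\bar\Psi_n\|\leq2$ and
$$\Psi_n\Omega-\eta_n\to0,\qquad\bar\Psi_n\Omega-J_{\rho_n}\eta_n\to0.$$

\Proof By covariance we may replace $I_1$ by $I_+$. Let
$\Phi_\pm\in F_\rho(I_\pm)$ be isometries. Let $\Phi$ be a Gaussian average
of $\Phi_+$ over the modular flow, and define
$$Yx\Omega=\rho(x)\Delta_\rho^{1/2}\Phi\Omega\qquad(x\in M).$$
If $\Xi\in F_\rho(I_-)$ is entire for the modular flow, then
$(\Xi\Omega,Yx\Omega)=(x^*\Omega,\Xi^*\Delta_\rho^{1/2}\Phi\Omega)$. The last
vector is entire for $\Delta$, so this expression is continuous in $x\Omega$.
Thus $Y^*$ is defined on the vectors $\Xi\Omega$, which form a core for
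$\Delta_\rho^{1/2}$. In particular $Y$ is closable, and we pass to its
closure. Moreover
\begin{equation}\label{Y}
(\Delta_\rho^{1/2}\Xi\Omega,\rho(x)\Phi\Omega)=(Y^*\Xi\Omega,Jx^*\Omega),
\end{equation}
first for entire $x$ and then for all $x\in M$.

Let $e'\in M'$ be the spectral projection of $|Y-\Phi_-|$ for an interval
$[0,u]$. Put $e=Je'J$ and $\Psi=\rho(e)\Phi$. By (\ref{Y}),
$\Delta_\rho^{1/2}\Psi\Omega=Ye'\Omega$. So $\Psi$ is regular, with
$\bar\Psi=J_\rho Ye'J$ and $\|\bar\Psi\|\leq1+u$. It is nonzero for large
$u$.

For a light sequence, the norm convergence of the states implies that
$\eta_n$ is close to a vector which induces $\omega_0$ exactly on the type
III factor $A(I_\mp)$. So we can choose $\Phi_\pm\Omega-\eta_n\to0$. Since
$\eta_n$ is asymptotically invariant, also $\Phi\Omega-\eta_n\to0$ and
$Y\Omega-\eta_n\to0$. Taking $u=1$, we find $(1-e')\Omega\to0$ and
$Ye'\Omega-\eta_n\to0$. Finally,
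$\rho(1-e)\Phi_-\Omega=\Phi_-(1-e)\Omega\to0$, so that
$\Psi\Omega-\eta_n\to0$. \QED

The next criterion for finite statistics goes back to \cite{DHR}. We need it
for reducible representations.

\stat{2.6.~Lemma} If $\lambda\times\sigma$ contains the vacuum
representation, then $\lambda$ has a nonzero subrepresentation with finite
statistics.

\Proof Pass to the real line, and localize $\lambda$ in $(0,1)$ and $\sigma$
in $(-1,0)$. The two endomorphisms commute. Let $R\in A((-1,1))$ be an
isometry which intertwines the identity with $\sigma\lambda$. Then
$X=R^*\lambda(R)$ is a self-intertwiner of $\lambda$.

Let $u_t=U_\lambda(t)U(-t)$ be the translation cocycle. For $t>1$ one has
$\lambda(R)=u_tRu_t^*$ and
$u_t=\sigma(u_t)=U_{\sigma\lambda}(t)U_\sigma(-t)$. Hence
$$(\Omega,Xu_t\Omega)=(R\Omega,u_tR\Omega)=(R\Omega,U_\sigma(-t)R\Omega).$$
By positivity of the energy this cannot vanish for all $t>1$. So $X\neq0$.

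Let $p\neq0$ be the spectral projection of $XX^*$ for $[\delta,\infty)$, with
$\delta>0$. The map $\phi=R^*\sigma(\cdot)R$ is a normal left inverse of
$\lambda$ on $A((-1,1))$. From $xX=R^*\lambda(\sigma(x)R)$ we get
$X^*x^*xX\leq\lambda\phi(x^*x)$, and therefore
$\delta\,px^*xp\leq p\,\lambda\phi(x^*x)$. This is a Pimsner--Popa bound for
the subrepresentation defined by $p$, which thus has finite index. \QED

For a light sequence, the unit vectors
$\dot\eta_n=L_{-1}\eta_n/\sqrt{2\epsilon_n}$ have a limit $\dot\eta$ in
$\hat\rho$ with $L_0\dot\eta=\dot\eta$. We call the subrepresentation
generated by $\dot\eta$ the {\it tangent representation}. The growth
condition enters in the following step.

\stat{2.7.~Proposition} Let $A$ satisfy (\ref{cardy}). Then either $A$ is
completely rational, or there is a light sequence in irreducible
representations whose tangent representation has an irreducible
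subrepresentation with finite statistics.

\Proof Suppose first that $\nu(\{0\})>0$. Let $\rho$ be irreducible, let
$\Psi\neq0$ be regular in $I_1$, and let $h_0$ be an eigenvalue of $L_0$
which occurs in $\Psi\Omega$. The component of $\Theta$ with $L_0=0$ is a
vacuum vector, and its norm tends to $1$ as $\ell\to\infty$. So
$m_\Psi(\{h_0\})$ stays bounded below, and by Prop.\ 2.3 so does
$\ee^{\ell h_0}m_{\bar\Psi}(\{-h_0\})$. The part of $\bar\Psi\Theta$ with
$L_0>0$ contributes to the latter at most
$$\|\bar\Psi\|^2\,\zeta(\ell)^{-1}\int_{h>h_0}\ee^{-\ell(h-h_0)}d\nu(h),$$
which tends to zero. Hence $\bar\rho\times\pi_\beta$ contains the vacuum for
some integer $\ell$. By Lemma 2.6, $\rho$ has finite statistics, and by
Frobenius reciprocity it is contained in $\pi_\beta$. Thus there are only
countably many irreducible sectors, all with finite statistics. By the
dichotomy theorem of Longo and Xu \cite{LX}, $A$ is completely rational.

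Now let $\nu(\{0\})=0$, and put $V(x)=\nu([0,x])$. We may assume $N\geq0$.
The function $V(x)x^{-N-1}$ is unbounded near zero, since otherwise
$\zeta(\ell)=O(\ell^{-N-1})$, contrary to (\ref{cardy}). Maximize it on
$[1/n,1]$, and move from the maximum to the left until the support of $\nu$
is reached. This gives points $0<x_n\to0$ in the support with
$$V(x)\leq(x/x_n)^{N+1}V(x_n)\qquad(x_n\leq x\leq1).$$
Put $\ell_n=1/x_n$, and let $\pi_n,\Theta_n$ be the corresponding data of
Lemma 2.1. Since $\zeta(\ell_n)\geq\ee^{-1}V(x_n)$, the distributions of
$\ell_nL_0$ in $\Theta_n$ are tight. Decomposing $\pi_n$ into a direct
integral \cite{KLM}, we find irreducible representations $\rho_n$ and a light
sequence $\eta_n$ with $\frac12\leq\ell_n\epsilon_n\leq2$.

Assume that its tangent representation has no subrepresentation with finite
statistics. Let $\Psi_n$ be the fields of Lemma 2.5. We claim that
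\begin{equation}\label{drift}
\hbox{the law of $w/\epsilon_n$ under $m_{\Psi_n}$ tends to the unit mass at
$1$.}
\end{equation}
By tightness, it suffices to treat the component $\xi_n$ of $\Theta_n$ with
$L_0\leq K\epsilon_n$, for each fixed $K$. The limit $\hat\xi$ is M\"obius
invariant, and the vectors $\dot\xi_n=L_{-1}\xi_n/\sqrt{2\epsilon_n}$ are
bounded.

Fix $z$ in the unit disc close to the midpoint of $I_1$. If $\eta$ has
bounded energy, then $\ee^{zL_{-1}}\eta$ is the image of a vector of bounded
energy under a M\"obius transformation $g$ for which $g^{-1}I_1'$ is short.
By (\ref{HT}), Lemma 2.4 therefore applies to
$$Y_n(z)=\ee^{zL_{-1}}\eta_n\times\xi_n\qquad\hbox{and}\qquad
\dot Y_n=\ee^{zL_{-1}}\dot\eta_n\times\dot\xi_n.$$
Vectors of bounded energy are analytic for the M\"obius group, so
(\ref{HT}) also allows us to differentiate in $z$ and in the group. Let $E$
be the spectral projection of $L_0$ for $[0,\delta]$, with
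$0<\delta\leq\frac14$. Both $\Psi_n\Omega$ and $\ee^{zL_{-1}}\eta_n$ tend to
the invariant vector $\hat\eta$. So Lemma 2.4 gives
\begin{equation}\label{approx}
\Psi_n\xi_n-EY_n(z)\to0.
\end{equation}

The Ward identities for $L_0$ and $L_{-1}$ read
$$z\partial_zY_n=Q\,Y_n,\qquad
L_{-1}\partial_zY_n=\partial_z^2Y_n+2\epsilon_n\dot Y_n,$$
where $Q=L_0-L'-\epsilon_n$. Since $EL_{-1}=0$, they imply
$$Q(Q-1)EY_n=-2\epsilon_nz^2E\dot Y_n.$$
On $EY_n$ one has $|Q|\leq\frac12$ for large $n$. Therefore
$$\epsilon_n^{-1}\|QEY_n\|\leq4\|E\dot Y_n\|.$$
The limit of the right side is at most
$4\|E(\ee^{zL_{-1}}\dot\eta\times\dot\xi)\|$, where $\dot\xi=\lim\dot\xi_n$.
This product lies in the DHR product of the tangent representation with
$\hat\pi$, which contains no vacuum by Lemma 2.6. So the bound tends to zero
with $\delta$. Together with (\ref{approx}) and
$\lim\|\Psi_n\xi_n\|=\|\hat\xi\|$, this proves (\ref{drift}).

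The light sequence $J_{\rho_n}\eta_n$ has the conjugate tangent
representation. Hence (\ref{drift}) also holds for $\bar\Psi_n$, and
$m_{\bar\Psi_n}(\{w<0\})\to0$. But Prop.\ 2.3 gives
$$m_{\bar\Psi_n}(\{w<0\})\geq
\ee^{-4}\,m_{\Psi_n}(\{0<w<2\epsilon_n\})\to\ee^{-4}.$$
This contradiction proves the claim. \QED

It remains to identify the sector just found. The vectors of finite energy
in $H$ form a unitary vertex operator algebra \cite{HT2}. Its fields can be
inserted in correlation functions together with local operators, and so are
local relative to $A$. The hermitean vectors of energy one form a compact Lie
algebra $\mathfrak g(A)$. Its rank is at most $c$ by the Sugawara
construction. The currents $x\in\mathfrak g(A)$ satisfy linear energy bounds,
so that $\ee^{ix(f)}\in A(I)$ for real $f$ supported in $I$. They act in
every representation, and their modes obey $[L_m,x_k]=-kx_{m+k}$.

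We call a current {\it free} if $x_0=0$ on $H$. The free currents generate a
subnet $U(1)^n$, of which $H$ carries a multiple of the vacuum
representation. By duality for this subnet and the splitting theorem for
tensor products with a factor \cite{GK},
\begin{equation}\label{split}
A=U(1)^n\otimes A^\circ,
\end{equation}
where $A^\circ$ is a conformal net with central charge $c-n$ and without
free currents.

\stat{2.8.~Lemma} Let $\lambda$ be a subrepresentation as in Prop.\ 2.7.
Then $\lambda$ has statistics phase $1$, and trivial monodromy with every
sector with finite statistics. If $A$ has no free currents, then the ground
state energy of $\lambda$ is $1$.

\Proof The component of $\dot\eta$ in $\lambda$ is nonzero and has energy
$1$. So the statistics phase is $1$, by the spin-statistics theorem
\cite{GL}. For every sector $\sigma$ with finite statistics, there is a
polynomial in local operators which is central in all representations. Its
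value in an irreducible sector with finite statistics is the normalized trace
of the monodromy with $\sigma$ \cite{FRS}. It is a scalar in each $\rho_n$,
hence in $\hat\rho$. This scalar is $1$, because $\hat\rho$ contains the
vacuum. So the monodromy of $\lambda$ with $\sigma$ is a unitary with
normalized trace $1$, that is, the identity.

If the ground state energy is not $1$, then $\lambda$ is the vacuum
representation. We show that this produces a free current. Some
$x\in\mathfrak g(A)$ has $x_1\dot\eta\neq0$, and
$x_1\dot\eta_n=x_0\eta_n/\sqrt{2\epsilon_n}$. Since $x_0$ commutes with $L_0$,
we can replace $\eta_n$ by another unit vector of the same energy such that
$\epsilon_n^{-1/2}(\eta_n,x_0\eta_n)$ does not tend to zero. Let $\omega_n$
be its state. Then
$$(x,j)=\lim\epsilon_n^{-1/2}\omega_n(x_0)\qquad(x\in\mathfrak g(A))$$
defines a nonzero $j\in\mathfrak g(A)$. It is the projection of
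$\lim\epsilon_n^{-1/2}L_{-1}\eta_n$ onto the vacuum representation generated
by $\hat\eta$. For smooth $a\in A(I)$ it follows that
$$\epsilon_n^{-1/2}\omega_n([L_1,a])\to(j,a\Omega),\qquad
\epsilon_n^{-1/2}\omega_n([L_{-1},a])\to-(a^*\Omega,j).$$
Let $f$ be smooth and equal to the angle $\theta$ near the closure of $I$,
and put $\varphi_I(a)=i\omega_0([j(f),a])$ with $j(f)=\sum\hat f_kj_k$. By
the commutation relations, the two limits are $\varphi_I([L_{\pm1},a])$.

We integrate these relations along the M\"obius flow which contracts $I$ to
its midpoint. Let $a_1$ be the Fourier component of $\rho_n(a)$ which raises
the energy by one. Then $a_1^*\eta_n=0$, and as in \cite{B} locality gives
$$\|a_1\eta_n\|^2=\frac1{2\pi}\int\ee^{-i\theta}
\omega_n([a^*,r_\theta a])\,d\theta\leq|I|\,\|a\|^2.$$
Hence $\epsilon_n^{-1/2}|\omega_n([L_{\pm1},a])|\leq(2|I|)^{1/2}\|a\|$, which
decays exponentially along the flow, uniformly in $n$. Since the flow takes
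$a$ weakly to $\omega_0(a)$, we obtain
$$\epsilon_n^{-1/2}(\omega_n(a)-\omega_0(a))\to\varphi_I(a).$$
Take $a=a'a''$, with smooth factors localized in arcs with disjoint closures.
There are two ways to join these to an arc $I$, and the left side is the same
for both. The two functions $f$ can be chosen to agree on the first arc and
to differ by $2\pi$ on the second. So $\omega_0(a'[j_0,a''])=0$. By the
Reeh--Schlieder theorem $j_0=0$, and $j$ is free. \QED

We can now prove the main result.

\stat{2.9.~Theorem} Let $A$ be a conformal net with central charge $c$, and
suppose that $Z(\beta)\geq\beta^N\ee^{\pi^2c/6\beta}$ for some $N$ and some
sequence $\beta\to0$. Then there are an integer $0\leq n\leq c$, a completely
rational net $A\rat$ with central charge $c-n$, and a compact Lie group $G$
of automorphisms of $B=U(1)^n\otimes A\rat$ such that
$$A\cong B^G.$$
The group $G$ acts faithfully on the currents of $B$.

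\Proof Decompose $A$ as in (\ref{split}). The partition function of one
abelian current is at most $\ee^{\pi^2/6\beta}$, so $A^\circ$ again satisfies
(\ref{cardy}). If $A^\circ$ is completely rational, we are done.

Otherwise, consider all irreducible sectors of $A^\circ$ with finite
statistics and ground state energy $1$ which have trivial monodromy with
every sector with finite statistics. By Prop.\ 2.7 and Lemma 2.8 there is at
least one. Any finite set of them, with their conjugates, generates a
symmetric category with bosonic statistics. The Doplicher--Roberts
construction \cite{DR,Mu,C} gives a local conformal extension with the same
stress-energy tensor, whose fixpoint net under a compact group is $A^\circ$.
Each of the sectors occurs in it, with its statistical dimension as
multiplicity, and contributes new currents. The dimension of a compact Lie
algebra of rank at most $c$ is bounded in terms of $c$. So there are only
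finitely many such sectors, and we take all of them.

Let $A^+$ be the tensor product of this extension with $U(1)^n$. It has the
following properties.

(i) $A$ is the fixpoint net of $A^+$ under the group of all automorphisms
which fix $A$ pointwise. This group acts faithfully on $\mathfrak g(A^+)$,
because the chosen sectors generate its representation category.

(ii) Every automorphism of $A$ extends to $A^+$. Indeed, it preserves the
decomposition (\ref{split}) and permutes the chosen sectors, and the
Doplicher--Roberts extension is unique.

(iii) $A^+$ has central charge $c$, satisfies (\ref{cardy}), and
$\dim\mathfrak g(A^+)>\dim\mathfrak g(A)$.

By (iii) the construction can be repeated, and by the bound on the dimension
it stops. We obtain a finite tower $A\subset A^+\subset\dots\subset B$ in
which $B^\circ=A\rat$ is completely rational. Let $G$ be the group of
automorphisms of $B$ which preserve each member of the tower and fix $A$
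pointwise. It is compact by the split property. By (ii), the groups in (i)
for all steps lift to $G$, so that $B^G=A$. If an element of $G$ acts
trivially on $\mathfrak g(B)$, then (i) shows inductively that it acts
trivially on each member of the tower. Thus $G$ is a closed subgroup of the
orthogonal group of $\mathfrak g(B)$. \QED

Fixpoint nets of strongly additive nets under compact groups are strongly
additive \cite{X}. The irreducible sectors of $U(1)^n\otimes A\rat$ are
tensor products \cite{KLM} and have finite statistics. Hence we obtain

\stat{2.10.~Corollary} A conformal net which satisfies (\ref{cardy}) is
strongly additive. If it has an irreducible sector with infinite statistics,
then it is the fixpoint net of a nontrivial compact Lie group, and it has a
sector with ground state energy $1$ and finite permutation statistics.

\section{Comments}
We have shown that, for theories which obey Cardy's formula up to a power,
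free currents and gauge symmetry account for every failure of rationality.
The criterion involves only the vacuum character. It passes to all
extensions with the same stress-energy tensor.

The model of \cite{RT} illustrates each step. There
$Z(\beta)\sim{\rm const}\cdot\beta^{3/2}\ee^{\pi^2/6\beta}$, and near zero
the measure $\nu$ is proportional to $\sin^2(2\pi q)\,dq$ with $h=q^2$. The
ground states of the continuum sectors $[h=q^2]$ form a light sequence as
$q\to0$. In the realization of \cite{RT}, $L_{-1}$ maps such a ground state
to $2qQ^3_{-1}\Omega$. So the tangent vector is the Cartan current, and the
tangent representation is the sector $[h=1]$ of dimension three. Our
construction returns the $SU(2)$ current algebra and the group $SO(3)$, which
are the input in \cite{RT}. In general, the Theorem supplies the
presentation as a fixpoint net from which a computation of fusion rules can
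start. We have not carried out that computation here.

The hypothesis (\ref{cardy}) is also necessary for the conclusion, at least
when $A\rat$ is the net of a strongly rational unitary vertex operator
algebra. In that case $Z_B$ satisfies (\ref{cardy}) by modular invariance
\cite{Z}, and the generators of $G$ are bounded by multiples of $L_0$. One
has $Z_A(\beta)=\int_G\Tr(g\,\ee^{-\beta L_0})\,dg$. The integrand is
nonnegative, since it is the scalar product of the positive elements
$[\ee^{-\beta L_0/2}]$ and $[g\,\ee^{-\beta L_0/2}]$ in the proof of Lemma
2.1. The mean energy is $O(\beta^{-2})$ by Lemma 2.2, so the integrand
exceeds $Z_B/2$ on a ball with radius of order $\beta^2$. Thus
$Z_A\geq{\rm const}\cdot\beta^{2\dim G}Z_B$.

In particular, the Virasoro nets with $c>1$ are not fixpoint nets of this
kind. For them $\nu$ is supported on $h\geq(c-1)/24$, and $Z$ falls short of
Cardy's formula by an exponential factor. Lemmas 2.1 and 2.2 and Prop.\ 2.3
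still hold, but $\Theta$ no longer approaches the vacuum. We do not know
whether a conformal net can fall short by a factor which is smaller than
every power of $\beta$ but not exponentially small. If it cannot, then the
Theorem holds whenever $\log Z(\beta)\sim\pi^2c/6\beta$.

\end{document}
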